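\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm,fullpage}
\usepackage[colorlinks=false]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ba}{\bm a}
\newcommand{\be}{\bm e}
\newcommand{\bh}{\bm h}
\newcommand{\bv}{\bm v}
\newcommand{\bx}{\bm x}
\newcommand{\by}{\bm y}
\newcommand{\bz}{\bm z}
\newcommand{\bA}{\bm A}
\newcommand{\bB}{\bm B}
\newcommand{\bE}{\bm E}
\newcommand{\bI}{\bm I}
\newcommand{\bW}{\bm W}
\newcommand{\bX}{\bm X}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sN}{\mathcal{N}}
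\newcommand{\sP}{\mathcal{P}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sX}{\mathsf{X}}
\DeclareMathOperator{\GOE}{GOE}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\vect}{vec}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\title{Average-Case Matrix Discrepancy:\\ Exact Asymptotics and the Satisfiability Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the operator norm discrepancy of $T$ independent $n\times n$ matrices from the Gaussian orthogonal ensemble up to a factor $1+o(1)$, for every growth rate of $T$.
First, in the critical regime $T/n^2\to\tau$, we show that the discrepancy divided by $\sqrt T$ converges to a constant $\kappa_*(\tau)$, given by a Parisi-type variational formula over a free Brownian motion.
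This locates the satisfiability threshold at every margin, answering questions of Kunisky and Zhang (2023) and Maillard (2024).
The main new tool is an interpolation that shows good signings exist without a second moment computation and without any product structure in the constraint.
Second, we find the asymptotics whenever $T/n^2\to\infty$, closing a logarithmic gap left by Kunisky, Oertel, Wengiel, and Zhang (2024).
\end{abstract}

\tableofcontents

\section{Introduction}

We first recall what is known about balancing random matrices.
The discrepancy of symmetric $n\times n$ matrices $\bA_1,\dots,\bA_T$ is
\begin{equation}
\Delta(\bA_1,\dots,\bA_T):=\min_{\bx\in\{\pm1\}^T}\Big\|\sum_{i=1}^T x_i\bA_i\Big\|,
\end{equation}
measured in operator norm.
Throughout, the $\bA_i$ are independent samples from $\GOE(n,\frac1n)$: their entries on and above the diagonal are independent centered Gaussians, of variance $2/n$ on the diagonal and $1/n$ elsewhere.
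We abbreviate their discrepancy to $\Delta$.
A fixed signing has norm $(2+o(1))\sqrt T$, and the question is how much better the best signing is.
Kunisky and Zhang introduced this problem and proved the following.

\begin{theorem}[\cite{KZ}]\label{thm:kz}
There are constants $c,C>0$ such that $c\sqrt T\,4^{-T/n^2}\le\Delta\le Cn$ with high probability.
\end{theorem}

\noindent
These bounds have the same order when $T\asymp n^2$, and \cite{KZ} asked for the leading constant as a function of $T/n^2$.
Maillard bounded that constant on both sides.

\begin{theorem}[\cite{Mai}]\label{thm:mai}
For fixed $\kappa\in(0,2]$ and $\bW\sim\GOE(n,\frac1n)$,
\begin{equation}\label{eq:ldp}
\lim_{n\to\infty}\frac1{n^2}\log\PP[\|\bW\|\le\kappa]=\frac{\kappa^4}{128}-\frac{\kappa^2}8+\frac12\log\frac\kappa2+\frac38=:-\tau_1(\kappa)\log2.
\end{equation}
There is an explicit $\tau_2(\kappa)>\tau_1(\kappa)$ such that, if $T/n^2\to\tau$, then with high probability $\Delta>\kappa\sqrt T$ when $\tau<\tau_1(\kappa)$, and $\Delta\le\kappa\sqrt T$ when $\tau>\tau_2(\kappa)$.
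\end{theorem}

\noindent
The gap can be large: as $\kappa\uparrow2$, $\tau_1(\kappa)$ tends to $0$ and $\tau_2(\kappa)$ to about $5.67$.
Under a technical hypothesis, Maillard also showed that the second moment method fails just above $\tau_1(\kappa)$ for $\kappa$ between about $0.718$ and $1.652$.
He asked for the true threshold, which recent work \cite{KL} lists as open at fixed $\kappa$.
Even the convergence of $\Delta/\sqrt T$ was not known.

For $T\ge Cn^2\log T$, Kunisky, Oertel, Wengiel, and Zhang \cite{KOWZ} proved that $\Delta$ is $(1+o(1))\,2e^{-3/4}\sqrt T\,4^{-(1+o(1))T/n^2}$ with high probability.
They left open the range between $n^2$ and $n^2\log n$.
In this paper we settle both of the remaining ranges.

\subsection{Notation}

Vectors and matrices are bold, and $\|\cdot\|$ is the Euclidean or operator norm.
We write $N:=n(n+1)/2$ and $\tr_n:=\frac1n\Tr$.
For symmetric $\bX$, the vector $\vect(\bX)\in\RR^N$ lists the numbers $\sqrt{n/2}\,X_{ii}$ and $\sqrt n\,X_{ij}$ for $i<j$.
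Thus $\vect(\bA_i)\sim\sN(\bm0,\bI_N)$ and $\langle\vect(\bX),\vect(\bX')\rangle=\frac{n^2}2\tr_n(\bX\bX')$.
Limits are taken as $n\to\infty$ unless we say otherwise.

\subsection{Main Results: The Critical Regime}

Our formula has two ingredients. The first describes a single sign being decided gradually.

\begin{definition}[Plans]
A \emph{plan} of length $P\ge0$ is a martingale $(m_s)_{0\le s\le P}$ with values in $[-1,1]$, together with a standard Brownian motion $W$ in the same filtration.
We associate to it the functions
\[
g(s):=\EE m_s^2,\qquad \sigma(s):=\tfrac{d}{ds}\EE[m_sW_s].
\]
Let $\sC$ be the set of continuous, concave, nonincreasing $\chi:[0,1]\to(0,\infty)$.
For a continuous $\chi\ge0$ and a finite measure $\pi$ on $[0,1]$, define
\begin{equation}
\sS(\chi):=\sup_{\text{plans}}\int_0^P\Big(\sigma(s)-\tfrac12\chi(g(s))\Big)ds,\qquad
\sP(\pi):=\inf_{\chi\in\sC}\Big\{\frac12\int\chi\,d\pi+\sS(\chi)\Big\},
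\end{equation}
where the supremum is over plans of all lengths.
\end{definition}

\noindent
The second ingredient is the large $n$ limit of Brownian motion on symmetric matrices.

\begin{definition}[Free Brownian functionals]
Let $(Z_q)_{0\le q\le1}$ be a free Brownian motion with trace $\tr$.
Let $\sH$ be the real Hilbert space obtained by completing the self-adjoint polynomials in the $Z_q$ under $\langle X,Y\rangle=\tr(XY)$.
Let $E_q$ be the orthogonal projection onto the closure of the polynomials in $(Z_r)_{r\le q}$.
For $Y\in\sH$, write $\|Y\|_2:=\langle Y,Y\rangle^{1/2}$ and $\|Y\|_1:=\tr|Y|$, and let $\pi_Y$ be the measure on $[0,1]$ with $\pi_Y([0,q])=\|E_qY\|_2^2$.
\end{definition}

\begin{theorem}[Asymptotics: critical regime]\label{thm:main}
If $T/n^2\to\tau\in(0,\infty)$, then $\Delta/\sqrt T$ converges in probability to
\begin{equation}\label{eq:formula}
\kappa_*(\tau):=\sup_{Y\in\sH,\ \|Y\|_1\le1}\Big\{\langle Y,Z_1\rangle-\sqrt{2\tau}\,\sP(\pi_Y)\Big\}.
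\end{equation}
\end{theorem}

\noindent
The first term alone has supremum $\|Z_1\|=2$, the norm of a fixed signing.
The second term measures what the choice of signs gains against the test matrix $Y$.

\begin{corollary}[Satisfiability threshold]\label{cor:threshold}
The function $\kappa_*$ is a continuous decreasing bijection from $(0,\infty)$ to $(0,2)$. It is convex in $\sqrt\tau$, and $\kappa_*(\tau)=(1+o(1))\,2e^{-3/4}4^{-\tau}$ as $\tau\to\infty$.
Hence, for every $\kappa\in(0,2)$, with high probability a signing of norm at most $\kappa\sqrt T$ exists if $\tau>\kappa_*^{-1}(\kappa)$ and does not exist if $\tau<\kappa_*^{-1}(\kappa)$.
\end{corollary}

\subsection{Main Results: Many Matrices}

\begin{theorem}[Asymptotics: many matrices]\label{thm:many}
If $T/n^2\to\infty$, then with high probability
\[
\Delta=(1+o(1))\,2e^{-3/4}\sqrt T\;2^{-T/N}.
\]
\end{theorem}

\noindent
When $T/n^2\to0$, a union bound and \eqref{eq:ldp} give $\Delta=(2+o(1))\sqrt T$.
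So $\Delta$ is now determined to first order for all $T$.
In particular, the order $\sqrt T\,4^{-T/n^2}$ conjectured in \cite{KZ} is correct for the GOE exactly when $T=O(n^3)$.

\begin{rem}[Scope]
Like the Parisi formula, \eqref{eq:formula} is a variational problem that does not involve $n$. We do not evaluate it in closed form.
Our proof gives no efficient algorithm, and we do not treat the other ensembles of \cite{KZ}.
\end{rem}

\subsection{Related Work}

\paragraph{Random discrepancy}
Theorem~\ref{thm:many} is the matrix analog of a result of Turner, Meka, and Rigollet \cite{TMR}. As in that work and in \cite{KOWZ}, it is proved by the second moment method.
Efficient algorithms for the critical regime are studied in \cite{CE,KL}, and \cite{Sto} approaches the problem through random duality theory.

\paragraph{Perceptron models}
Variational formulas for the free energy of Ising perceptrons were recently proved in \cite{OAI,FS,CM}.
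In these models the potential is a sum of one term for each coordinate of the signed sum.
The operator norm has no such structure, so we cannot add constraints one at a time. We only ever add signs.

\paragraph{Proof techniques}
Our bound on what signings can achieve (Proposition~\ref{prop:upper}) follows Guerra's interpolation \cite{Gue}, with the concentration of overlaps obtained by perturbation in the spirit of \cite{Mou1}.
We use the control representation of \cite{BD,AC}, and a concavity property of Ising spins due to Chen, Issa, and Mourrat \cite{CIM}.
Martingale forms of the Parisi formula, related to our Lemma~\ref{lem:duality}, are due to Mourrat \cite{Mou2}.
Plans, and the drift that they produce, are familiar from incremental message passing \cite{EMS,HSS,CE}.

The step that we believe is new is the converse bound, Proposition~\ref{prop:lower}.
We replace the signs by a game in which a player watches a Brownian motion and pushes it in orthogonal directions at prescribed times.
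We then put the signs back one at a time and show that the value of the game does not decrease.
During this process the times of the player's moves travel toward zero and merge as sticky particles \cite{BG}.

\section{Plans and Duality}

\subsection{Nested Free Energies}

Suppose that $\omega_0,\omega_1,\dots,\omega_M$ are drawn in order, and that $\rho_i$ is the law of $\omega_i$ given the past.
Given a function $H$ of these variables and parameters $\zeta_1,\dots,\zeta_M>0$, set
\[
\Phi_M:=H,\qquad \Phi_{i-1}:=\frac1{\zeta_i}\log\int e^{\zeta_i\Phi_i}\,d\rho_i,\qquad F:=\EE\Phi_0.
\]
We call $F$ the \emph{free energy}. A parameter equal to zero means an ordinary average, and we put $\zeta_0:=0$.
Under the \emph{Gibbs law}, $\omega_0$ keeps its law and $\omega_i$ has density $e^{\zeta_i(\Phi_i-\Phi_{i-1})}$ with respect to $\rho_i$.
For a nested free energy, $\EE$ refers to this law, and $\EE_i$ and $\Cov_i$ are conditional on $\omega_0,\dots,\omega_i$.
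All of our variables are Gaussian or take finitely many values.

Let $H$ depend on a vector $\bh$ with bounded first and second derivatives, and write $\by:=\nabla_{\bh}H$ and $\by_i:=\EE_i\by$.
Differentiating the recursion gives
\begin{equation}\label{eq:hess}
\nabla\Phi_i=\by_i,\qquad \nabla^2\Phi_i=\EE_i\Big[\nabla^2H+\sum_{j>i}\zeta_j(\by_j-\by_{j-1})(\by_j-\by_{j-1})^\top\Big].
\end{equation}
If $\bh\sim\sN(\bm0,v\bI)$ is an independent component of $\omega_j$, then the heat equation and summation by parts give
\begin{equation}\label{eq:heat}
2\frac{\partial F}{\partial v}=\EE\big[\Tr\nabla^2\Phi_j+\zeta_j\|\by_j\|^2\big]
=\EE\Big[\Tr\nabla^2H+\zeta_M\|\by\|^2-\sum_{i=j}^{M-1}(\zeta_{i+1}-\zeta_i)\|\by_i\|^2\Big].
\end{equation}
Next, suppose that all parameters are at least $\zeta_*>0$, and that a change made after step $i$ replaces $\Phi_i$ by $\Phi_i'\ge\Phi_i+A$.
Applying Jensen's inequality at each earlier step,
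\begin{equation}\label{eq:tilt}
\Phi_0'-\Phi_0\ge\zeta_*^{-1}\log\EE_0e^{\zeta_*A}\ge\EE_0A.
\end{equation}

\begin{proposition}[\cite{BD,AC}]\label{prop:bd}
Let $\bB$ be a Brownian motion, $f$ a Lipschitz function, and $0=p_0\le\dots\le p_M=P$. Let $\zeta(s):=\zeta_i\ge0$ on $(p_{i-1},p_i]$.
The free energy of $f(\bB_P)$ with $\omega_i=\bB_{p_i}-\bB_{p_{i-1}}$ equals
\[
\sup_{\bv}\ \EE\Big[f\Big(\bB_P+\int_0^P\zeta\bv\,ds\Big)-\frac12\int_0^P\zeta\|\bv\|^2ds\Big].
\]
The supremum is over bounded processes that are progressively measurable in any given filtration in which $\bB$ is a Brownian motion.
\end{proposition}

\noindent
Write $\sI(\zeta,p)$ for this free energy when $f(w)=|w|$ on $\RR$.
Use $|w|=\max_{|x|\le1}xw$, let $m_s$ be the conditional expectation of $x$ at time $s$, and note that the best control is then $m_s$. This gives
\begin{equation}\label{eq:ising}
\sI(\zeta,p)=\sup_{\text{plans of length }P}\int_0^P\big(\sigma+\tfrac12\zeta g\big)ds.
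\end{equation}

\subsection{Operations on Plans}

The function $g$ of a plan is nondecreasing.
We may \emph{restrict} a plan to a subinterval.
We may \emph{mix} plans of equal length by a coin toss at time zero, which averages their functions $g$ and $\sigma$.
We may \emph{extend} a plan by rounding $m_P$ randomly to $\pm1$ with mean $m_P$, after which $g=1$ and $\sigma=0$.

Finally, for any $L\in\RR$ we may \emph{rescale} the part of a plan on an interval $J$, running it at constant speed over an interval of length $L^2|J|$.
Here the increments of $W$ are multiplied by $L$, so $\int_J\sigma$ is also multiplied by $L$. If $L=0$, the martingale makes a jump.

\begin{lemma}\label{lem:S}
Let $\chi\in\sC$.
\begin{enumerate}
\item We have $\sS(L\chi)=\sS(\chi)/L$ for $L>0$, and $0\le\sS(\chi)\le1/(2\chi(1))$.
\item Partition the time interval of a plan into intervals $J$, and let $g_J,\sigma_J$ be the averages of $g,\sigma$ over $J$. Then $\sum_J|J|\,\sigma_J^2/(2\chi(g_J))\le\sS(\chi)$.
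\item If $\beta>\chi(0)$, then $\sS(\min\{\chi,\beta(1-q)\})\le\sS(\chi)+(\log2)/\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part 1 follows from rescaling and from $\int_0^P\sigma=\EE[m_PW_P]\le\sqrt P$.
For Part 2, rescale each $J$ with $L=\sigma_J/\chi(g_J)$. By concavity, the average of $\chi(g)$ over $J$ is at most $\chi(g_J)$.
For Part 3, the two functions cross once. Cutting a plan where $g$ passes the crossing point bounds the left side by $\sS(\chi)+\sS(\beta(1-q))$.
By \eqref{eq:ising}, the last term equals $\sup_P\{\beta^{-1}\log\EE e^{\beta|W_P|}-\beta P/2\}\le(\log2)/\beta$.
\end{proof}

\subsection{Duality}

The next lemma is the zero-temperature form of \cite[Proposition 2.2]{CIM}. We give a proof to keep the paper self-contained.

\begin{lemma}\label{lem:concave}
If $0\le\gamma_1\le\dots\le\gamma_\ell$, then $\sI(\gamma,r)$ is concave in $r$ on the set $0\le r_1\le\dots\le r_\ell$.
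\end{lemma}
\begin{proof}
It suffices to treat $f(w)=\beta^{-1}\log\cosh(\beta w)$ in place of $|w|$ for each $\beta\ge\gamma_\ell$, at interior points $r$. Put $\gamma_{\ell+1}:=\beta$.
Let $\Phi(s,w)$ solve $\Phi_s+\frac12(\Phi_{ww}+\gamma(s)\Phi_w^2)=0$ with $\Phi(r_\ell,\cdot)=f$. It is even and convex in $w$, and the free energy is $\Phi(0,0)$.
The Gibbs law is that of the diffusion $dX=\gamma\Phi_w\,ds+dW$ started at $0$.
By \eqref{eq:heat} and $f''=\beta(1-f'^2)$, up to an additive constant,
\[
-\partial_{r_j}\Phi(0,0)=\tfrac12(\gamma_{j+1}-\gamma_j)\,G_j,\qquad G_j:=\EE\,\Phi_w(r_j,X_{r_j})^2.
\]
The function $\Phi_w(r_j,w)^2$ increases with $|w|$.

Raising $r_l$ for some $l<j$ leaves $\Phi(r_j,\cdot)$ unchanged and lowers $\gamma(\cdot)$.
The function $u=\Phi_w$ solves $u_s+\frac12u_{ww}+\gamma uu_w=0$ on $w>0$, with $u(s,0)=0$ and $uu_w\ge0$. By the maximum principle, $u$ is lowered too.
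So the drift of $|X|$ decreases, and comparison of one-dimensional diffusions gives $\partial_{r_l}G_j\le0$.
Raising all the $r_l$ by the same amount is the same as starting $X$ at a random point instead of $0$. This makes $|X_{r_j}|$ stochastically larger, so $\sum_l\partial_{r_l}G_j\ge0$.

The Hessian of $-\Phi(0,0)$ is therefore symmetric, with nonpositive off-diagonal entries and nonnegative row sums. Such a matrix is positive semidefinite.
\end{proof}

\begin{lemma}[Duality]\label{lem:duality}
Let $\pi$ be a measure on $[0,1]$ of mass $P>0$. Let $Q:[0,P]\to[0,1]$ be a nondecreasing function that maps Lebesgue measure to $\pi$.
For every $\delta>0$ there is a plan of length $P$ with
\[
\int_0^P\sigma\ge\sP(\pi)-\delta\qquad\text{and}\qquad\int_s^Pg\ge\int_s^PQ-\delta\quad\text{for all }s\in[0,P].
\]
\end{lemma}
\begin{proof}
Choose $c>0$ and an integer $\ell$ with $cP/2+2P/\ell<\delta$.
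Let $\sC_\ell$ be the cone of nonnegative, concave, nonincreasing functions $\phi$ that are affine on each $[\frac{j-1}\ell,\frac j\ell]$. Let $\phi^{(j)}\ge\phi$ be the affine extension of the $j$th piece.
For $0=r_0\le\dots\le r_\ell\le4/c^2$ and a plan $m$ of length $r_\ell$, put
\[
A(r,m,\phi):=\int_0^{r_\ell}\sigma+\frac c2(P-r_\ell)+\frac12\Big(\int\phi\,d\pi-\sum_{j=1}^\ell\int_{r_{j-1}}^{r_j}\phi^{(j)}(g)\,ds\Big).
\]
Plans longer than $4/c^2$ have negative value in the supremum defining $\sS(c+\phi)$.
For any other plan, we may take $r_j$ to be the time at which $g$ passes $j/\ell$.
Hence, for every $\phi\in\sC_\ell$,
\[
\sup_{r,m}A\ge\frac12\int(c+\phi)\,d\pi+\sS(c+\phi)\ge\sP(\pi).
\]

The function $\sup_mA$ is convex in $\phi$. By \eqref{eq:ising} it equals $\sI(\gamma,r)$ plus an affine function of $r$, where $-\gamma_j$ is the slope of $\phi^{(j)}$. So it is concave in $r$ by Lemma~\ref{lem:concave}.
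Sion's minimax theorem gives a single $r$ with $\sup_mA\ge\sP(\pi)$ for all $\phi$.

For this $r$, the function $A$ depends on $m$ affinely, through the numbers $\int\sigma$ and $\int_{r_{j-1}}^{r_j}g$. By mixing, their possible values form a bounded convex set.
A second application of the minimax theorem gives a sequence of plans along which $\lim A\ge\sP(\pi)$ for all $\phi\in\sC_\ell$.
Taking $\phi=0$ gives $\lim\int\sigma\ge\sP(\pi)-cP/2$.
Since $\sC_\ell$ is a cone, we also have $\limsup\int_0^{r_\ell}\phi(g)\le\int\phi\,d\pi$ for each $\phi\in\sC_\ell$. In particular $r_\ell\le P$, so we may extend the plans to length $P$.

Let $\phi_a(q):=1-\max\{q,a\}$, which vanishes at $1$. Rounding $a$ to a multiple of $1/\ell$, we find that a plan far enough along the sequence satisfies $\int_0^P\phi_a(g)\le\int_0^P\phi_a(Q)+\delta$ for all $a\in[0,1]$.
For $a=g(s)$, the left side equals $s(1-a)+\int_s^P(1-g)$, while the integral on the right is at most $s(1-a)+\int_s^P(1-Q)$. This proves the second inequality.
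\end{proof}

\section{Comparison Inequalities}

Matrices play no role in this section. We assume $N\le C_0T$ and let $\ba_1,\dots,\ba_T\sim\sN(\bm0,\bI_N)$ be independent. We write $(\bB_q)_{0\le q\le1}$ for a standard Brownian motion in $\RR^N$.
Call $U:\RR^N\to\RR$ \emph{admissible} if $\|\nabla U\|\le\sqrt T$ and $\nabla U$ is $1$-Lipschitz. We will bound
\[
\OPT(U):=\EE\max_{\bx\in\{\pm1\}^T}U\Big(\frac1{\sqrt T}\sum_{i=1}^Tx_i\ba_i\Big)
\]
on both sides, with errors that are uniform in $U$.
Convolving with a narrow Gaussian changes $U$ by at most $1$, so we may assume that $U$ is smooth.

\subsection{Adding One Sign}

Fix constants $\zeta_*,\epsilon\in(0,1)$ and $\beta,L,k,C_1\ge1$.

\begin{definition}[Systems]
A \emph{schedule} is a sequence $\zeta_1,\dots,\zeta_M\in[\zeta_*,\beta]$ with $\zeta_1=\zeta_*$, $\zeta_M=\beta$, and $|\zeta_{i+1}-\zeta_i|\le L/M$.
A \emph{system} with $t$ signs is a nested free energy of the following form.
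\begin{enumerate}
\item The variable $\omega_0$ is $(\ba_1,\dots,\ba_T)$, and $\omega_M=\bx$ is uniform on $\{\pm1\}^t$.
\item At most $k$ of the other steps are \emph{choice steps}. There $\omega_i$ is uniform on a set of size at most $e^{C_1T}$ that depends only on the earlier choice steps.
\item The remaining steps are \emph{Gaussian steps}, with $\omega_i=\bz_i\sim\sN(\bm0,v_i\bI_N)$, where $v_i\ge\epsilon/M$ and $\sum_iv_i\le2$.
\item We have $H=U(T^{-1/2}\sum_{l\le t}x_l\ba_l+\sum_i\bz_i+\bm d)$, where $\bm d$ is a function of the choice steps.
\item The parameter of step $i$ is $\zeta_i+\eta_i$, where $(\zeta_i)$ is a schedule and $\eta\in[0,1/M]^M$.
\end{enumerate}
\end{definition}

\noindent
In a system, $\by$ denotes $\nabla U$ evaluated at the argument in item 4. We write $\EE_\eta$ for the uniform average over $\eta$.
Constants $C$ in this section do not depend on $M$ or $T$. The notations $O(\cdot)$ and $o(\cdot)$ refer to $T\to\infty$ with everything else fixed.

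Let $F^\circ$ be the free energy after we set $\eta=0$ and subtract $\epsilon/M$ from each $v_i$. Then
\begin{equation}\label{eq:reg}
|F-F^\circ|\le(C_0+2\beta)\epsilon T+CT/M.
\end{equation}
Indeed, $|\partial F/\partial v_i|\le N+2\beta T$ by \eqref{eq:hess} and \eqref{eq:heat}.
Also, $\partial F/\partial\zeta_i$ is $\zeta_i^{-2}$ times the mean relative entropy of the Gibbs law of $\omega_i$ with respect to $\rho_i$. This derivative is at most $v_iT/2$ for a Gaussian step, by the logarithmic Sobolev inequality, and at most $CT$ for any other step.

\begin{lemma}\label{lem:cavity}
Let $0=q_0\le\dots\le q_M=1$ increase only at Gaussian steps.
Let $\sX$ and $\sX^+$ be systems such that $\sX^+$ is obtained from $\sX$ by adding one sign and lowering each $v_i$ by $(q_i-q_{i-1})/T$.
Put $p_0:=0$, and for $i\ge1$ put $p_i:=\EE\|\by_i\|^2/T$, computed in $\sX^+$. Define $\chi_i:=\sum_{j>i}\zeta_j(q_j-q_{j-1})$ and
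\[
\Psi:=\sup_{\text{plans of length }p_M}\ \sum_{i=1}^M\int_{p_{i-1}}^{p_i}\Big(\sigma+\frac{\zeta_i}2(g-q_i)-\frac{\chi_i}2\Big)ds.
\]
Then $\EE_\eta|F(\sX^+)-F(\sX)-\Psi|\le\zeta_*+(\log2)/\beta+C/\sqrt M+o(1)$, uniformly over such systems.
\end{lemma}
\begin{proof}
Note that $p_i$ is nondecreasing and at most $1$. Replacing $\zeta_i$ by $\zeta_i+\eta_i$ changes $\Psi$ by at most $1/M$, so in this proof $\zeta_i$ denotes the perturbed parameter.

\emph{Step 1: Interpolation.}
Let $x$ be the new sign and $\ba$ its vector. For $u\in[0,1]$, modify $\sX$ as follows.
Lower $v_i$ by $u(q_i-q_{i-1})/T$, and add $\sqrt{u/T}\,x\ba$ to the argument of $U$.
Also add $\sqrt{1-u}\,xW_{p_M}$ to $H$, where $W$ is an independent Brownian motion whose increment over $[p_{i-1},p_i]$ is drawn in step $i$.

Let $F_u$ be the resulting free energy. Then $F_1=F(\sX^+)$.
At $u=0$ the new sign is decoupled from the rest, so $F_0-F(\sX)$ is within $(\log2)/\beta$ of $\sI(\zeta,p)$.
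We apply \eqref{eq:heat} to $\ba$, to the $\bz_i$, and to the increments of $W$. The terms $\Tr\nabla^2U+\zeta_M\|\by\|^2$ cancel because $x^2=1=q_M$, leaving
\begin{equation}\label{eq:deriv}
\frac{dF_u}{du}=-\frac12\sum_{i=0}^{M-1}(\zeta_{i+1}-\zeta_i)\,\EE\Big[\frac{\|\EE_i[x\by]\|^2}T-q_i\frac{\|\by_i\|^2}T-p_i(\EE_ix)^2\Big]-\frac{\zeta_Mp_M}2.
\end{equation}
If the $i$th bracket is replaced by $-q_ip_i$, the right side becomes $-\frac12\sum_i\zeta_i(q_ip_i-q_{i-1}p_{i-1})$.
By \eqref{eq:ising}, this quantity plus $\sI(\zeta,p)$ equals $\Psi$.

It remains to bound the cost of the replacement. The index $i=0$ costs at most $\zeta_1/2$.
The at most $k+1$ indices for which step $i+1$ is not Gaussian cost $C/M$.
By Cauchy--Schwarz, $\|\EE_i[x\by]-(\EE_ix)\by_i\|^2\le\|\Cov_i\by\|$. So each other index costs at most
\begin{equation}\label{eq:cost}
\frac CM\,\EE\Big[\Big(\frac{\|\Cov_i\by\|}T\Big)^{1/2}+\Big|\frac{\|\by_i\|^2}T-p_i\Big|\Big].
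\end{equation}
Fix such an $i$, and let $v$ and $\zeta$ be the variance and parameter of step $i+1$.
Put $D_i:=\EE_i\|\by_{i+1}-\by_i\|^2$, so that $\sum_i\EE D_i\le T$.

\emph{Step 2: The covariance.}
Differentiate with respect to a shift in the argument of $U$. The shift can be moved onto the Gaussian density of $\bz_{i+1}$, which gives
\[
v\nabla^2\Phi_i=\Cov_i(\by_{i+1},\bz_{i+1}),\qquad \Cov_i\bz_{i+1}=v\bI+v^2\zeta\nabla^2\Phi_i.
\]
Let $\lambda$ be the largest eigenvalue of $\nabla^2\Phi_i$. Cauchy--Schwarz along its eigenvector gives $v^2\lambda^2\le D_i(v+v^2\zeta\lambda)$, so $\lambda\le2\zeta D_i+1/(v\zeta)$.
On the other hand, \eqref{eq:hess} gives $\nabla^2\Phi_i\succeq\zeta_*\Cov_i\by-\bI$. Hence
\begin{equation}\label{eq:cov}
\|\Cov_i\by\|\le CD_i+O(1).
\end{equation}

\emph{Step 3: The norm.}
Let $K$ be the relative entropy of the Gibbs law of $\omega_{i+1}$, given the past, with respect to $\rho_{i+1}$.
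We have $\EE_i\bz_{i+1}=v\zeta\by_i$, and so $K\ge v\zeta^2\|\by_i\|^2/2$. Together with the logarithmic Sobolev inequality, this gives
\begin{equation}\label{eq:kl}
\|\by_i\|^2\le\frac{2K}{v\zeta^2}\le\|\by_i\|^2+D_i+O(1),
\end{equation}
where the last term comes from $W$.
Let $\bar K$ be the value of $\EE K$ in $\sX^+$. The same bounds show that $2\bar K/(v\zeta^2)$ lies in $[Tp_i,Tp_{i+1}]$, up to an error $O(1)$.

We now vary $\vartheta:=1/\zeta$ while keeping $p$ fixed. Let $\bar F(\vartheta)$ be the free energy of $\sX^+$, and let $\delta:=T^{-1/4}$.
By the Gibbs variational principle, replacing $\vartheta$ by $\vartheta\mp\delta$ raises $\Phi_i$ by at least $\pm\delta K$. So \eqref{eq:tilt} gives
\[
\zeta_*^{-1}\log\EE_0e^{\pm\zeta_*\delta(K-\bar K)}\le\Phi_0(\vartheta\mp\delta)-\Phi_0(\vartheta)\mp\delta\bar K.
\]
Taking expectations at $u=1$ shows that $R_\pm:=\bar F(\vartheta\mp\delta)-\bar F(\vartheta)\mp\delta\bar K$ is nonnegative.

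For every $u$, and at each of the three values of $\vartheta$, we have $\EE|\Phi_0-\bar F|=O(\sqrt T)$. This is because $\Phi_0$ is $\sqrt T$-Lipschitz in $\omega_0$ and \eqref{eq:deriv} is $O(1)$.
Using the inequality $\EE_0X_+\le\log2+(\log\EE_0e^X)_+$, we obtain
\[
\delta\,\EE|K-\bar K|\le R_++R_-+O(\sqrt T).
\]
Now $R_++R_-$ is a second difference of the $O(T)$-Lipschitz function $\bar F$. Its average over $\eta_{i+1}$ is therefore $O(\delta^2T)$.
Thus $\EE_\eta\EE|K-\bar K|=O(T^{3/4})$, and \eqref{eq:kl} gives
\begin{equation}\label{eq:norm}
\EE_\eta\EE\Big|\frac{\|\by_i\|^2}T-p_i\Big|\le\EE_\eta\Big[\frac{\EE D_i}T+p_{i+1}-p_i\Big]+o(1).
\end{equation}
By \eqref{eq:cov}, \eqref{eq:norm}, and Cauchy--Schwarz, the sum of \eqref{eq:cost} over $i$ has average at most $C/\sqrt M+o(1)$. Integrating over $u$ completes the proof.
\end{proof}

\subsection{Upper Bounds: An Increasing Schedule}

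\begin{proposition}\label{prop:upper}
Fix $\chi\in\sC$. Let $U$ be admissible, and put $U^\star(\by):=\sup_{\bh}\{U(\bh)-\langle\by,\bh\rangle\}$.
Let $\by$ be a function of $\bB$ with $\|\by\|\le\sqrt T$, and let $\pi_{\by}([0,q]):=\EE\|\EE[\by\mid(\bB_r)_{r\le q}]\|^2$. Then, uniformly in $U$ and $\by$,
\[
\OPT(U)\le\EE\big[U^\star(\by)+\langle\by,\bB_1\rangle\big]+\frac12\int\chi\,d\pi_{\by}+T\sS(\chi)+o(T).
\]
\end{proposition}
\begin{proof}
Let $\beta>2\chi(0)$, and let $\tilde\chi:=\min\{\chi,\frac\beta2(1-q)\}$. Then $\gamma:=-\tilde\chi'$ is nondecreasing with values in $[0,\beta/2]$.
We use the schedule that rises linearly from $\zeta_*$ to $\beta$, with no choice steps.
For $i\ge1$, let $q_i$ be the length of the set $\{\gamma\le\zeta_i\}$.
Put $\zeta(q):=\zeta_i$ on $(q_{i-1},q_i]$ and $\hat\chi(q):=\int_q^1\zeta$.
For large $M$ we have $q_{M-1}=1$ and $\tilde\chi\le\hat\chi\le\chi+\zeta_*$.

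Let $\sX_t$ be the system with $t$ signs, $\bm d=\bm0$, and $v_i=\epsilon/M+(1-t/T)(q_i-q_{i-1})$. We apply Lemma~\ref{lem:cavity} to $\sX_t$ and $\sX_{t+1}$.
Here $\chi_i=\hat\chi(q_i)$. Since the schedule increases, the line $q\mapsto\chi_i-\zeta_i(q-q_i)$ lies above $\hat\chi$.
So, whatever the $p_i$ are, Lemma~\ref{lem:S} gives
\[
\Psi\le\sS(\hat\chi)\le\sS(\tilde\chi)\le\sS(\chi)+(2\log2)/\beta.
\]
At one end of the interpolation, $F^\circ(\sX_T)\ge\OPT(U)-(T\log2)/\beta$.
At the other end, we insert $U(\bh)\le U^\star(\by)+\langle\by,\bh\rangle$ in Proposition~\ref{prop:bd} and maximize over the control:
\[
F^\circ(\sX_0)\le\EE\big[U^\star(\by)+\langle\by,\bB_1\rangle\big]+\frac12\int_0^1\zeta(q)\,\pi_{\by}([0,q])\,dq.
\]
The last integral equals $\int\hat\chi\,d\pi_{\by}$, which is at most $\int\chi\,d\pi_{\by}+\zeta_*T$.
Now sum over $t$ and use \eqref{eq:reg}. Choosing $\beta$ large, then $\zeta_*$ and $\epsilon$ small, and then $M$ large makes the total error an arbitrarily small multiple of $T$.
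\end{proof}

\subsection{Lower Bounds: An Oscillating Schedule}

\begin{proposition}\label{prop:lower}
Fix a plan of length $P>0$ and an integer $k$. Let $g_j,\sigma_j$ be the averages of $g,\sigma$ over $J_j:=(\frac{(j-1)P}k,\frac{jP}k]$.
Suppose that $0\le a_1\le\dots\le a_k\le1$ satisfy $\sum_{j\ge l}a_j\le\sum_{j\ge l}g_j$ for every $l$. Then there are $c_1,\dots,c_k\in\RR$ with
\begin{equation}\label{eq:c}
\frac Pk\sum_jc_j=\int_0^P\sigma,\qquad\frac Pk\sum_j\frac{c_j^2}{2\chi(a_j)}\le\sS(\chi)\quad\text{for all }\chi\in\sC,
\end{equation}
for which the following holds. Let $U$ be admissible, and let each $\be_j\in\RR^N$ be a function of $(\bB_q)_{q\le a_j}$, with $\sum_j\be_j\be_j^\top\preceq\bI$. Then, uniformly in $U$ and the $\be_j$,
\[
\OPT(U)\ge\EE\,U\Big(\bB_1+\sqrt{TP/k}\,\sum_jc_j\be_j\Big)-o(T).
\]
\end{proposition}
\begin{proof}
\emph{Step 1: Sticky particles.}
A \emph{block} $I$ is a set of consecutive indices. We write $g_I,\sigma_I$ for the averages of $g_j,\sigma_j$ over $I$.
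Start particle $j$ at position $a_j$, in a block of its own. During the time $\lambda\in[0,1]$, each block $I$ moves left at speed $g_I$, and blocks merge when they meet.
Let $I(j,\lambda)$ be the block of $j$ at time $\lambda$, and put
\[
s_j(\lambda):=\int_\lambda^1g_{I(j,\lambda')}\,d\lambda',\qquad c_j(\lambda):=\int_\lambda^1\sigma_{I(j,\lambda')}\,d\lambda',\qquad c_j:=c_j(0).
\]
Then $0\le s_1(\lambda)\le\dots\le s_k(\lambda)\le1-\lambda$, and $s_j(\lambda)$ is constant on each block present at time $\lambda$.

At time $1$, the rightmost block $I$ is at position $|I|^{-1}\sum_{j\in I}(a_j-g_j)\le0$. So every particle ends at a nonpositive position, which means that $a_j\le s_j(0)$.
The identity in \eqref{eq:c} holds because averaging over blocks preserves sums.
The function $(c,s)\mapsto c^2/\chi(s)$ is convex, and it is nondecreasing in $s$. By Jensen's inequality and Part 2 of Lemma~\ref{lem:S},
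\[
\frac Pk\sum_j\frac{c_j^2}{2\chi(a_j)}\le\int_0^1\frac Pk\sum_j\frac{\sigma_{I(j,\lambda)}^2}{2\chi(g_{I(j,\lambda)})}\,d\lambda\le\sS(\chi).
\]

\emph{Step 2: A game.}
Fix $\delta>0$ and a $\delta/\sqrt k$-net of the unit ball that contains $\bm0$ and has size $e^{O(T)}$.
For $\lambda=t/T$, consider a player who knows $\ba_1,\dots,\ba_t$ and watches $\bB$ until time $1-\lambda$.
At time $s_j(\lambda)$ the player picks $\be_j$ in the net, subject to $\sum_{l\le j}\be_l\be_l^\top\preceq\bI$.
At the end the player picks $\bx\in\{\pm1\}^t$ and receives
\[
U\Big(\frac1{\sqrt T}\sum_{l\le t}x_l\ba_l+\bB_{1-\lambda}+\bm d\Big),\qquad\bm d:=\sqrt{TP/k}\,\sum_jc_j(\lambda)\be_j.
\]
Let $V_t$ be the best expected payoff, so that $V_T=\OPT(U)$.
Given $\be_j$ as in the statement, the net points nearest to $(1-\delta)\be_j$ form a legal strategy for $t=0$. Its payoff differs from the one in the statement by at most $C\delta T$, with $C$ independent of $\delta$.
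So it suffices to prove that $V_T\ge V_0-o(T)$.

Moving the $s_j$ and $c_j$ by $O(1/T)$ changes $V_t$ by $O(\sqrt T)$, so we may assume that the merging times are multiples of $1/T$.
There are fewer than $k$ of them. It therefore suffices to show that $V$ drops by at most $o(T)$ across an interval of $\lambda$ on which the blocks $I_1<\dots<I_d$ are fixed.

\emph{Step 3: From the game to a system.}
We take a schedule that starts at $\zeta_*$, makes $d$ excursions up to $\beta$ and back to $\zeta_*$, and finally rises to $\beta$. It is monotone on each slope, and $L$ is of order $k\beta$.
At the top of the $b$th excursion we put a choice step, which draws $(\be_j)_{j\in I_b}$ uniformly among the legal moves.
The Brownian increments before, between, and after the moves are drawn in the $d+1$ valleys, in steps with $\zeta_i=\zeta_*$.
Every Gaussian step gets an extra variance $\epsilon/M$. Call the resulting system $\sX_t$.

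By Gaussian concentration, a valley step of variance $v$ differs from an ordinary average by at most $\zeta_*vT/2$.
A step of parameter $\beta$ over a finite set differs from a maximum by at most $1/\beta$ times the logarithm of the size of the set. Hence
\begin{equation}\label{eq:game}
|F^\circ(\sX_t)-V_t|\le\zeta_*T+(kC_1+1)T/\beta.
\end{equation}

We pass from $\sX_t$ to $\sX_{t+1}$ in two stages. First we add the sign and lower the variances, obtaining a system $\sX_t^+$. Then we change $\bm d$.
The first stage is covered by Lemma~\ref{lem:cavity}, with $q_i=g_{I_b}$ on the $b$th excursion and $q_i=1$ on the final rise.
Since $q_i$ increases only in the valleys, we have $\chi_i\le\zeta_*$.

\emph{Step 4: The new sign pays for the change in $\bm d$.}
Let $\nu_j:=\EE\langle\by,\be_j\rangle/\sqrt T$, computed in $\sX_t^+$.
The change in $\bm d$ has norm $O(T^{-1/2})$. So Taylor's theorem and \eqref{eq:tilt} give
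\begin{equation}\label{eq:loss}
F(\sX_{t+1})\ge F(\sX_t^+)-\Lambda-O(1/T),\qquad\Lambda:=\sqrt{P/k}\,\sum_{b=1}^d\sigma_{I_b}\sum_{j\in I_b}\nu_j.
\end{equation}
We claim that $\Psi\ge\Lambda-\zeta_*$.

Put $n_0:=0$ and $n_b:=\sum_{j\in I_1\cup\dots\cup I_b}\nu_j^2$.
If step $i$ is at or after the $b$th choice step, then the $\be_j$ in this sum are known at step $i$. Hence
\begin{equation}\label{eq:bessel}
n_b\le\frac1T\,\EE\sum_{j\in I_1\cup\dots\cup I_b}\langle\by_i,\be_j\rangle^2\le p_i.
\end{equation}
We build a new plan by rescaling the part of the given plan on $\bigcup_{j\in I_b}J_j$ to the interval $[n_{b-1},n_b]$, choosing the sign that makes its contribution to $\int\sigma$ nonnegative.
We then extend it from time $n_d$ to time $p_M$. Call its functions $\tilde g$ and $\tilde\sigma$. By Cauchy--Schwarz,
\[
\int\tilde\sigma=\sum_b|\sigma_{I_b}|\sqrt{|I_b|P/k}\,\sqrt{n_b-n_{b-1}}\ge\Lambda.
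\]

The function $\tilde g$ is nondecreasing. Its average over an interval $[u,u']$ is therefore at least $g_{I_b}$ whenever $u\ge n_{b-1}$ and $u'\ge n_b$.
Fix a level $z\in(\zeta_*,\beta)$. The steps of the $b$th excursion with $\zeta_i>z$ are consecutive and include the choice step.
By \eqref{eq:bessel}, their intervals $[p_{i-1},p_i]$ join into such an interval $[u,u']$, on which $q_i=g_{I_b}$.
On the final rise, $\tilde g=1=q_i$ by \eqref{eq:bessel}. Integrating over $z$, we find that
\[
\sum_i(\zeta_i-\zeta_*)\int_{p_{i-1}}^{p_i}(\tilde g-q_i)\,ds\ge0.
\]
Since $|\tilde g-q_i|\le1$, $\chi_i\le\zeta_*$, and $p_M\le1$, the claim follows.

Combining the claim with Lemma~\ref{lem:cavity} and \eqref{eq:loss}, we obtain
\[
\EE_\eta\big[F(\sX_{t+1})-F(\sX_t)\big]\ge-2\zeta_*-(\log2)/\beta-C/\sqrt M-o(1).
\]
We sum over $t$ and apply \eqref{eq:reg} and \eqref{eq:game} at both ends. Choosing $\beta$ large, then $\zeta_*$ and $\epsilon$ small, and then $M$ large completes the proof.
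\end{proof}

\section{Discrepancy Asymptotics}

\subsection{Free Probability Preliminaries}

We identify symmetric matrices with $\RR^N$ through $\vect$, so that $\bB$ becomes a matrix Brownian motion with $\bB_1\sim\GOE(n,\frac1n)$.
We use the following standard facts; see \cite[Chapter 5]{AGZ} and \cite{BS}.
\begin{enumerate}
\item The projections $E_q$ are strongly continuous in $q$, and $E_0Y=\tr Y$.
\item Let $R$ be a self-adjoint polynomial in finitely many time points, and let $f$ be continuous with polynomial growth. Then $\tr_nf(R(\bB))\to\tr f(R(Z))$ in every $L^p$.
\item For such $R$, we have $\EE\tr_n\big(\EE[R(\bB)\mid(\bB_r)_{r\le q}]^2\big)\to\|E_qR(Z)\|_2^2$.
\end{enumerate}
The second fact is Voiculescu's asymptotic freeness. The third follows from it by considering two Brownian motions that agree until time $q$ and then continue independently.

Suppose that $T/n^2\to\tau\in(0,\infty)$, and put $\theta:=2\tau$. For $\kappa\ge0$, define
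\[
\Gamma(Y,\chi):=\langle Y,Z_1\rangle-\kappa\|Y\|_1-\frac12\int\chi\,d\pi_Y-\theta\sS(\chi).
\]
By Part 1 of Lemma~\ref{lem:S}, we have $\sqrt\theta\,\sP(\pi)=\inf_\chi\{\frac12\int\chi\,d\pi+\theta\sS(\chi)\}$, and $\Gamma(LY,\chi/L)=L\,\Gamma(Y,\chi)$ for $L>0$. Therefore
\begin{equation}\label{eq:criterion}
\kappa\ge\kappa_*(\tau)\quad\Longleftrightarrow\quad\Gamma(Y,\chi)\le0\ \text{ for all }Y\in\sH\text{ and }\chi\in\sC.
\end{equation}

Let $\mathcal K\subset\RR^N$ be the operator norm ball of radius $\kappa$. Its support function is $h_{\mathcal K}(\vect\bX)=\frac{n^2}2\kappa\tr_n|\bX|$. We will use the function
\[
U(\bh):=\min_{\|\by\|\le\sqrt T}\Big\{\langle\by,\bh\rangle+h_{\mathcal K}(\by)+\tfrac12\|\by\|^2\Big\}=-\max_{0\le r\le\sqrt T}\Big\{r\dist(\bh,\mathcal K)-\tfrac12r^2\Big\}.
\]
It is admissible, because $-U$ is the conjugate of a $1$-strongly convex function on the ball of radius $\sqrt T$.
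It vanishes on $\mathcal K$ and satisfies $-\frac12\dist(\bh,\mathcal K)^2\le U(\bh)\le0$.

\subsection{Lower Bounds: Test Matrices}

\begin{lemma}\label{lem:unsat}
If $0\le\kappa<\kappa_*(\tau)$, then $\Delta>\kappa\sqrt T$ with high probability.
\end{lemma}
\begin{proof}
By \eqref{eq:criterion}, there is a pair with $\Gamma(Y,\chi)>0$. By density we may take $Y=R(Z)$ to be a polynomial.
Replacing the pair by $(LY,\chi/L)$ for small $L$, we may also assume that $\frac12\|Y\|_2^2<\Gamma(Y,\chi)$ and $\|Y\|_2^2<\theta$.

Let $\by:=-\vect R(\bB)$ if this vector has norm at most $\sqrt T$, which happens with high probability, and let $\by:=\bm0$ otherwise.
We have $U^\star(\by)\le h_{\mathcal K}(\by)+\frac12\|\by\|^2$. So Proposition~\ref{prop:upper} and Facts 2 and 3 give
\[
\limsup\frac2{n^2}\OPT(U)\le-\Gamma(Y,\chi)+\frac12\|Y\|_2^2<0.
\]
The maximum in the definition of $\OPT(U)$ is a $\sqrt T$-Lipschitz function of the $\ba_i$, so it is negative with high probability. On that event no normalized signed sum lies in $\mathcal K$.
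\end{proof}

\subsection{Upper Bounds: Approximate Solutions}

\begin{lemma}\label{lem:sat}
If $\kappa\ge\kappa_*(\tau)$, then with high probability some signing has $T^{-1/2}\sum_ix_i\bA_i$ within Frobenius distance $o(\sqrt n)$ of a matrix of norm at most $\kappa$.
\end{lemma}
\begin{proof}
By Markov's inequality, it suffices to show that $\OPT(U)\ge-o(T)$. Fix $\epsilon\in(0,1)$. In this proof $C$ depends only on $\theta$.

\emph{Step 1: Choosing $\chi$ and $Y$.}
Define
\[
J(Y,\chi):=\Gamma(Y,\chi)-\tfrac12\|Y\|_2^2-\epsilon^2\chi(0).
\]
Taking $Y=0$ and $\chi\equiv1/\epsilon$ shows that $\sup J\ge-C\epsilon$.
For each $\chi$, the function $J$ is continuous and strongly concave in $Y$, so it has a unique maximizer.
Choose $\chi\in\sC$ and its maximizer $Y$ so that $J(Y,\chi)\ge\sup J-\theta\epsilon^2$.
Since $\Gamma\le0$ by \eqref{eq:criterion}, we have
\begin{equation}\label{eq:small}
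\|Y\|_2^2\le C\epsilon,\qquad\chi(0)\le C/\epsilon.
\end{equation}

Let $D:=\int\chi(q)\,dE_qY$, which is the gradient of $\frac12\int\chi\,d\pi_Y$ with respect to $Y$.
Optimality of $Y$ gives $\langle Z_1-D-Y,X\rangle\le\kappa\|X\|_1$ for all $X\in\sH$. That is, in operator norm,
\begin{equation}\label{eq:ball}
\|Z_1-D-Y\|\le\kappa.
\end{equation}
By uniqueness, $Y$ is odd under $Z\mapsto-Z$. So $E_0Y=0$, and $\pi_Y$ has no atoms by Fact 1.

Let $\pi$ be $\pi_Y/\theta$ plus an atom of mass $2\epsilon^2/\theta$ at $0$. Comparing $J(Y,\chi)$ with $J(Y,\chi')$ for all $\chi'\in\sC$ gives
\begin{equation}\label{eq:nearopt}
\frac12\int\chi\,d\pi+\sS(\chi)\le\sP(\pi)+\epsilon^2.
\end{equation}

\emph{Step 2: Choosing a plan.}
Take $P$, $Q$, and a plan from Lemma~\ref{lem:duality} for this $\pi$ and a small $\delta$.
For $1\le j\le k$, put $b_j:=Q((j-1)P/k)$ and $a_j:=\max\{b_j-k\delta/P,0\}$.
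The conclusion of Lemma~\ref{lem:duality} shows that the $a_j$ satisfy the hypothesis of Proposition~\ref{prop:lower}. Let $c_j$ be the coefficients that it provides.

Write $o_*(1)$ for a quantity that tends to zero as first $\delta\to0$ and then $k\to\infty$. Then $\frac Pk\sum_j\chi(a_j)=\int\chi\,d\pi+o_*(1)$.
Expanding the square and using \eqref{eq:c} and \eqref{eq:nearopt}, we get
\[
\frac Pk\sum_j\frac{(c_j-\chi(a_j))^2}{2\chi(a_j)}\le\sS(\chi)-\int_0^P\sigma+\frac12\int\chi\,d\pi+o_*(1)\le\epsilon^2+o_*(1).
\]
By \eqref{eq:small}, it follows that $\frac Pk\sum_j(c_j-\chi(a_j))^2\le C\epsilon+o_*(1)$.

Put $Y_1:=0$, and $Y_j:=E_{a_j}(E_{b_j}-E_{b_{j-1}})Y$ for $j\ge2$. These are orthogonal, and $\|Y_j\|_2^2\le\pi_Y((b_{j-1},b_j])\le\theta P/k$.
Since $b_1=0$, $\chi$ is monotone, and $\pi_Y$ has no atoms,
\[
\limsup_{\delta\to0}\Big\|\sum_j\chi(a_j)Y_j-D\Big\|_2^2\le\frac{\theta P}k\Big(\sum_{j\ge2}\big(\chi(b_{j-1})-\chi(b_j)\big)^2+\chi(0)^2\Big)\le\frac{2\theta P\chi(0)^2}k.
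\]
So we may fix $k$ and $\delta$ such that $\|\sum_jc_jY_j-D\|_2^2\le C\epsilon$.

\emph{Step 3: Returning to matrices.}
Approximate a slightly shrunken $Y_j$ by a self-adjoint polynomial $R_j$ in $(Z_q)_{q\le a_j}$.
We can do this so that the Gram matrix of the $R_j(Z)$ has norm strictly less than $\theta P/k$, while still $\|\sum_jc_jR_j(Z)-D\|_2^2\le C\epsilon$.
By \eqref{eq:small} and \eqref{eq:ball}, the element $X:=Z_1-\sum_jc_jR_j(Z)$ is within $C\sqrt\epsilon$ in $\sH$ of an operator of norm at most $\kappa$.
Hence $\tr(|X|-\kappa)_+^2\le C\epsilon$.

Define $\be_j:=-\sqrt{k/(TP)}\,\vect R_j(\bB)$, unless this would violate $\sum_{l\le j}\be_l\be_l^\top\preceq\bI$, in which case put $\be_j:=\bm0$.
By Fact 2, with high probability the second case never occurs.
We have $\dist(\vect\bX,\mathcal K)^2=\frac{n^2}2\tr_n(|\bX|-\kappa)_+^2$. So Proposition~\ref{prop:lower} and Fact 2 give $\liminf\OPT(U)/n^2\ge-C\epsilon$. Since $\epsilon$ was arbitrary, the lemma follows.
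\end{proof}

\subsection{The Critical Regime: Proof of Theorem~\ref{thm:main}}

A small Frobenius error may still be large in operator norm. We remove it using a few fresh matrices.

\begin{lemma}\label{lem:correct}
Let $\|\bE\|_F=o(n^{3/2})$, and let $\bA_1,\dots,\bA_{T'}$ be independent of $\bE$, with $T'\asymp n^2$.
With high probability, there are signs with $\|\bE+\sum_ix_i\bA_i\|\le(2+o(1))\sqrt{T'}$.
\end{lemma}
\begin{proof}
Write $\bE=r\hat\bE$ with $\|\hat\bE\|_F=1$. Decompose $\bA_i=\xi_i\hat\bE+\bA_i^\perp$, where $\xi_i\sim\sN(0,2/n)$ is independent of $\bA_i^\perp$.
With high probability, $\sum_i|\xi_i|\asymp n^{3/2}$ exceeds $r$, and $\max_i|\xi_i|\le1$.
Choosing each sign greedily, as a function of the $\xi_i$ alone, then gives $|r+\sum_ix_i\xi_i|\le1$.
The sum $\sum_ix_i\bA_i^\perp$ has the law of $\sqrt{T'}\bA_1^\perp$, whose norm is $(2+o(1))\sqrt{T'}$ with high probability.
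\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound is Lemma~\ref{lem:unsat}.
For the upper bound, fix $\epsilon\in(0,1)$. Apply Lemma~\ref{lem:sat} to the first $\lfloor(1-\epsilon)T\rfloor$ matrices, with $\kappa=\kappa_*((1-\epsilon)\tau)$.
This gives a signed sum $\bX+\bE$ with $\|\bX\|\le\kappa\sqrt T$ and $\|\bE\|_F=o(n^{3/2})$.
Applying Lemma~\ref{lem:correct} to the remaining matrices, we find that with high probability
\[
\Delta/\sqrt T\le\kappa_*((1-\epsilon)\tau)+2\sqrt\epsilon+o(1).
\]
The function $\kappa_*$ takes values in $[0,2]$ and is a supremum of affine functions of $\sqrt\tau$. It is therefore continuous on $(0,\infty)$, and we may let $\epsilon\to0$.
\end{proof}

\subsection{Many Matrices: Proof of Theorem~\ref{thm:many}}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Let $p(\kappa):=\PP[\|\bW\|\le\kappa]$ for $\bW\sim\GOE(n,\frac1n)$.
On the ball of radius $\kappa$, the density of $\bW$ is within a factor $e^{n^2\kappa^2/4}$ of its maximum.
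Hence $p(\kappa)^{1/N}=w_n\kappa\,e^{O(\kappa^2)}$ for some $w_n$ that does not depend on $\kappa$.
Comparing with \eqref{eq:ldp} at small fixed $\kappa$ shows that $w_n\to e^{3/4}/2$.

Fix $c\ne0$ and put $\kappa:=e^c\cdot2e^{-3/4}2^{-T/N}$. Let $X$ be the number of signings of norm at most $\kappa\sqrt T$.
Then $\EE X=2^Tp(\kappa)=e^{(c+o(1))N}$. For $c<0$, this gives the lower bound.

Now let $c>0$. Two normalized signed sums of correlation $\rho$ have the joint law of $\bW$ and $\rho\bW+\sqrt{1-\rho^2}\,\bW'$, where $\bW'$ is an independent copy of $\bW$.
Given $\bW$, Anderson's inequality shows that the second has norm at most $\kappa$ with probability at most $p(\kappa/\sqrt{1-\rho^2})\le(1-\rho^2)^{-N/2}p(\kappa)$. Thus
\[
\frac{\EE X^2}{(\EE X)^2}\le\sum_{j=0}^T2^{-T}\binom Tj\min\Big\{(1-\rho_j^2)^{-N/2},\frac1{p(\kappa)}\Big\},\qquad\rho_j:=1-\frac{2j}T.
\]
Put $j_*:=N/\log^2(T/N)$. We split the sum into three parts.
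\begin{enumerate}
\item If $|\rho_j|\le\frac12$, the minimum is at most $e^{N\rho_j^2}$. Since the correlation of two uniform signings is subgaussian, these terms contribute at most $(1-2N/T)^{-1/2}=1+o(1)$.
\item The terms with $\min\{j,T-j\}\le j_*$ contribute at most $2(eT/j_*)^{j_*}/\EE X=e^{o(N)-cN}$.
\item For the other terms, $(1-\rho_j^2)^{-N/2}\le(T/j_*)^{N/2}=e^{o(T)}$. Their total binomial weight is at most $2e^{-T/8}$.
\end{enumerate}
So $\EE X^2=(1+o(1))(\EE X)^2$, and $X>0$ with high probability.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
By \eqref{eq:formula}, $\kappa_*$ is convex in $\sqrt\tau$ and nonincreasing, and it tends to $\|Z_1\|=2$ as $\tau\to0$.
It is positive by Theorems~\ref{thm:kz} and~\ref{thm:main}.
Given a sequence $\tau_j\to\infty$, apply Theorems~\ref{thm:main} and~\ref{thm:many} with $T=\lfloor\tau_jn_j^2\rfloor$, where $n_j$ grows sufficiently fast. This gives $\kappa_*(\tau_j)=(1+o(1))\,2e^{-3/4}4^{-\tau_j}$.
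Finally, a positive convex function that tends to zero is strictly decreasing.
\end{proof}

\end{document}
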